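\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up for the fKP-I equation]{Finite time blow-up for the fractional Kadomtsev-Petviashvili I equation}
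\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fractional KP-I equation on $\R^2$ has smooth solutions of finite mass and energy which blow up in finite time, for every order of dispersion $\alpha$ in an interval $(\alpha_0,\frac43)$ below the $L^2$ critical exponent. This confirms a conjecture of Linares, Pilod and Saut in that range. The blow-up is self-similar. Its profile bifurcates from the lumps of the critical equation, which are not assumed to be unique or nondegenerate.
\end{abstract}
\maketitle

\section{Introduction}

This paper is devoted to the formation of singularities for the \emph{fractional KP-I} (fKP-I) equation
\begin{equation}\label{fKP}
\left\{\begin{array}{l}
u_t+uu_x-D_x^\alpha u_x-\p_x^{-1}u_{yy}=0,\quad (x,y)\in\R^2,\ t>0,\\
u(0,x,y)=u_0(x,y),
\end{array}\right.
\end{equation}
where $D_x^\alpha$ has symbol $|\xi|^\alpha$. One recovers the usual KP-I equation for $\alpha=2$, and the KP-I version of the Benjamin-Ono equation for $\alpha=1$.

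The flow preserves the $L^2$ norm and the Hamiltonian
$$H_\alpha(u)=\int_{\R^2}\Big(\frac12|D_x^{\frac\alpha2}u|^2+\frac12|\p_x^{-1}u_y|^2-\frac16u^3\Big).$$
It commutes with the scaling $u\mapsto\mu^\alpha u(\mu^{1+\alpha}t,\mu x,\mu^{1+\frac\alpha2}y)$, for which $\alpha=\frac43$ is $L^2$ critical and $\alpha=\frac45$ is energy critical. When $\alpha>\frac43$, the two conservation laws and the anisotropic Gagliardo-Nirenberg inequality bound $\|D_x^{\alpha/2}u\|_{L^2}$ for all time.

Linares, Pilod and Saut \cite{LPS} solved the local Cauchy problem for $0<\alpha\le2$. We refer to \cite{IKT,SS,KSS} for the low regularity theory when $\alpha\ge2$. In the last section of \cite{LPS} (see also \cite{LPS2}) it is conjectured that solutions of \eqref{fKP} can blow up in finite time when $\frac45<\alpha\le\frac43$. The computations in \cite{BBN1} point in the same direction. To our knowledge, no finite energy blow-up solution was known for any $\alpha>0$.

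For KP-I equations with a higher power nonlinearity, blow-up has been studied through a transverse virial identity, see \cite{TF,Sa,Liu,Bo} and the discussion in \cite{KS}. That method argues by contradiction and does not describe the singularity. For \eqref{fKP} the identity reads
$$\frac{d^2}{dt^2}\int y^2u^2=8\int|\p_x^{-1}u_y|^2-\frac23\int u^3 .$$
The dilation $u\mapsto\mu^{1/2}u(x,\mu y)$ multiplies the two terms by $\mu^2$ and $\mu^{1/2}$. The nonlinearity is thus subcritical in the $y$ direction, and Glassey's convexity argument does not apply.

\medskip
Our main result, Theorem \ref{main}, is that \emph{there is $\alpha_0<\frac43$ such that, for every $\alpha\in(\alpha_0,\frac43)$, equation \eqref{fKP} has solutions with Schwartz initial data of finite energy for which $\|u(t)\|_{L^\infty}$ and $\|D_x^{\alpha/2}u(t)\|_{L^2}$ become infinite in finite time.} We also give the rate and the profile of the blow-up. In particular $\frac43$ is the exact exponent down to which the energy norm remains bounded.

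The scenario is modelled on the slightly supercritical NLS and generalized KdV equations, where self-similar solutions bifurcate from the critical soliton. See Merle, Rapha\"el and Szeftel \cite{MRS}, Koch \cite{Ko}, Lan \cite{La}, and Bahri, Martel and Rapha\"el \cite{BMR}. Those works rely on the nondegeneracy of the soliton, and on ordinary differential equations for the profile. Neither is available here. The profile equation is two-dimensional and nonlocal. Lumps exist \cite{dBS,BBN2}, but their uniqueness and nondegeneracy are known, as far as we are aware, only in the integrable case $\alpha=2$ \cite{LW,LWY}.

We replace nondegeneracy by a degree. We show that the lumps with nonnegative Fourier transform form a compact set of odd Leray-Schauder degree, modulo translations. The key point is that each of them is linearly stable against odd perturbations. Positivity of the Fourier transform was used for one-dimensional solitary waves by Albert \cite{Al} and, together with the fixed point index in cones, by Benjamin, Bona and Bose \cite{BBB}; see also \cite{LS}. The set of lumps then persists in the self-similar equation up to one scalar condition. That condition is a balance between the supercritical excess of mass and the mass radiated at low frequency. Finally, we pass from the profile to finite mass solutions by a finite codimension stability argument in the spirit of \cite{MRRS,Li}, in which a local smoothing estimate compensates for the quasilinear nature of \eqref{fKP}.

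\medskip
The paper is organized as follows. Section 2 collects basic facts on the Cauchy problem and on self-similar variables. Section 3 contains the statements and the linear estimates. Section 4 deals with the lumps. The profiles are constructed in Section 5, and the blow-up solutions in Section 6. The local smoothing estimate is proved in the Appendix.

\medskip
\noindent{\bf Notations.} We write $z=(x,y)$ and $k=(\xi,\eta)$. Functions of $z$ are real-valued. We normalize the Fourier transform by $f=\int e^{ik\cdot z}\hat f\,dk$, so that $\widehat{fg}=\hat f*\hat g$, and we set $\la f,g\ra=\int\hat f\,\overline{\hat g}\,dk$. We fix a radial function $\chi\in C_0^\infty(\R^2)$ with $0\le \chi\le1$, equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge2$, and put $\chi_r=\chi(\cdot/r)$. The ball $\{|z|<r\}$ is denoted by $B_r$.

The space $H^{s,w}$ has norm $\|\la z\ra^wf\|_{H^s}$. For an integer $j\ge2$, $\cH^j$ is the Hilbert space $\dot H^{1/2}\cap\dot H^j$, with
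$$\|f\|_{\cH^j}^2=\|f\|_{\dot H^{1/2}}^2+\sum_{|\mu|=j}\|\p^\mu f\|_{L^2}^2 .$$
We denote by $\cD$ the space of Schwartz functions whose Fourier transform has compact support in $\{\xi\ne0\}$. It is dense in $\cH^j$.

Throughout, $1\le\alpha\le\frac43$ and
$$\beta=1+\frac\alpha2,\qquad \nu=2-\frac\alpha2,\qquad s_c=1-\frac{3\alpha}4=\nu-\frac{1+\beta}2,$$
$$\omega=\xi|\xi|^\alpha+\frac{\eta^2}\xi,\qquad m=1+|\xi|^\alpha+\frac{\eta^2}{\xi^2},\qquad K=\frac1m,\qquad \cL=m(D).$$
We also write $K$ for the operator $K(D)$. Finally $\tau_\rho k=(\rho\xi,\rho^\beta\eta)$, and $E=\xi\p_\xi+\beta\eta\p_\eta$ is the generator of these dilations. Note that $Em=\alpha(m-1)$.

\section{Basic results on the Cauchy problem}

\subsection{Local theory}
Let $H^s_{-1}=\{f\in H^s:\p_x^{-1}f\in H^s\}$.

\begin{theorem}[{\cite[Theorem 2.1]{LPS}}]\label{lwp}
Let $s>2$ and $u_0\in H^s_{-1}$. Then \eqref{fKP} has a unique solution $u\in C([0,T];H^s_{-1})$, with $T$ depending only on $\|u_0\|_{H^s}$. It depends continuously on $u_0$, and it conserves the $L^2$ norm and $H_\alpha$.
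\end{theorem}

We recall the usual bound $\frac d{dt}\|u\|_{H^s}\lesssim\|\nabla u\|_{L^\infty}\|u\|_{H^s}$. It shows that a solution with datum in $\cD$ exists, and belongs to every $H^s_{-1}$, as long as $\|u(t)\|_{\cH^3}$ stays bounded.

\subsection{Self-similar variables}
Given $b>0$, we set
$$T=\frac1{(1+\alpha)b},\qquad \lambda=\Big(1-\frac tT\Big)^{\frac1{1+\alpha}}=e^{-b\sigma},$$
\begin{equation}\label{ssv}
u(t,x,y)=\lambda^{-\alpha}\,w\Big(\sigma,\frac x\lambda+\frac1b,\frac y{\lambda^\beta}\Big).
\end{equation}
Then \eqref{fKP} on $[0,T)$ is equivalent to
\begin{equation}\label{weq}
w_\sigma=\cA w-ww_x\quad(\sigma\ge0),\qquad \cA=\p_x\cL-b(\alpha+x\p_x+\beta y\p_y).
\end{equation}
In Fourier variables $\cA$ acts as $i\xi m+b(E+\nu)$. Equations involving $\cA$ are understood in this form, in the sense of distributions on $\{\xi\neq0\}$.

The phase $\Phi=\xi+\omega/(1+\alpha)$ satisfies $E\Phi=\xi m$. Hence
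$$\big(e^{i\Phi/b}\,\widehat{e^{\sigma\cA}f}\,\big)(k)=\rho^\nu\big(e^{i\Phi/b}\hat f\,\big)(\tau_\rho k),\qquad\rho=e^{b\sigma}.$$
This group multiplies the $L^2$ norm by $\rho^{s_c}$ and divides the size of frequencies by at least $\rho$. Since $s_c\le\frac14$, we get
\begin{equation}\label{decay}
\|e^{\sigma\cA}f\|_{\cH^j}\le e^{-b\sigma/4}\|f\|_{\cH^j},\qquad\sigma\ge0.
\end{equation}
A solution of $\cA W=0$ is invariant under $e^{\sigma\cA}$, so it vanishes if it lies in $\cH^j$. Therefore, if $W,h\in\cH^j$ and $\cA W=h$, then $W=-\int_0^\infty e^{\sigma\cA}h\,d\sigma$. In particular $(\cA W,W)_{\cH^j}\le-\frac b4\|W\|_{\cH^j}^2$, and
\begin{equation}\label{res}
N^\nu\big(e^{i\Phi/b}\hat W\big)(\tau_Nk)=-\frac1b\int_N^\infty\rho^\nu\big(e^{i\Phi/b}\hat h\big)(\tau_\rho k)\,\frac{d\rho}\rho,\qquad N>0 .
\end{equation}

\subsection{Product and energy estimates}
We have $\cH^2\subset L^4\cap L^\infty$. For $j=2,3,4$ and $r\ge1$, the Leibniz rule gives
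\begin{equation}\label{prod}
\|fg\|_{H^j}\lesssim\|f\|_{\cH^j}\|g\|_{\cH^j},\qquad\|\chi_rf\|_{\cH^j}\lesssim\|f\|_{\cH^j},
\end{equation}
the bound for $\chi_rf$ in $\dot H^{1/2}$ being scale invariant. For $v\in\cH^{j+1}$ we also have
\begin{equation}\label{transp}
|(av_x,v)_{\cH^j}|\lesssim\|a\|_{\cH^{\max(j,3)}}\|v\|_{\cH^j}^2 .
\end{equation}
Indeed, the $\dot H^{1/2}$ part is controlled by $\|av_x\|_{H^1}$. In the top order part one integrates by parts the term where all derivatives fall on $v$.

\begin{lemma}\label{stat}
There is $c>0$ with the following property. If $\|a\|_{\cH^4}\le cb$, $j\in\{3,4\}$ and $h\in\cH^j$, then $\cA W-aW_x=h$ has a unique solution $W\in\cH^j$, and $\|W\|_{\cH^j}\le\frac8b\|h\|_{\cH^j}$.
\end{lemma}

\begin{proof}
Replace $a\p_x$ by the bounded operator $J_\e a\p_xJ_\e$, where $J_\e=\chi(\e D)$. By \eqref{decay} and \eqref{transp}, the resulting semigroup on $\cH^j$ decays like $e^{-b\sigma/8}$. This solves the regularized equation with the stated bound, and a weak limit gives $W$. Uniqueness follows by taking the $\cH^2$ inner product of the homogeneous equation with $W$.
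\end{proof}

\section{Finite time blow-up for fKP-I}

We can now state our main result.

\begin{theorem}\label{main}
There exists $\alpha_0<\frac43$ such that the following holds for every $\alpha\in(\alpha_0,\frac43)$. There are $b>0$, $\gamma>0$, $U\in\cH^4\setminus\{0\}$ and $u_0\in\cD$ such that the solution of \eqref{fKP} belongs to $C([0,T);H^s_{-1})$ for all $s>2$, where $T=\frac1{(1+\alpha)b}$, and
\begin{equation}\label{conv}
\big\|\lambda^\alpha u\big(t,\lambda(x-\tfrac1b),\lambda^\beta y\big)-U\big\|_{\cH^3}\le C\lambda^\gamma,\qquad\lambda=\Big(1-\frac tT\Big)^{\frac1{1+\alpha}}.
\end{equation}
In particular $u$ blows up at time $T$: for some $c_1,c_2>0$, as $t\uparrow T$,
$$\|u(t)\|_{L^\infty}\sim c_1(T-t)^{-\frac\alpha{1+\alpha}},\qquad\|D_x^{\frac\alpha2}u(t)\|_{L^2}\sim c_2(T-t)^{-\frac{5\alpha-4}{4(1+\alpha)}}.$$
\end{theorem}

The function $U$ is the profile of an exact self-similar solution.

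\begin{theorem}\label{profile}
There exists $\alpha_0<\frac43$ such that for every $\alpha\in(\alpha_0,\frac43)$ there are $b>0$ and $U\in\cH^4\setminus\{0\}$, even in $y$, with
\begin{equation}\label{Ueq}
\cA U=UU_x .
\end{equation}
They can be chosen so that, as $\alpha\uparrow\frac43$, $b$ tends to $0$ and $U$ approaches in $\cH^3$ a compact set of nonzero solitary waves of the equation with $\alpha=\frac43$.
\end{theorem}

\begin{remark}
By scaling, $\|u_0\|_{L^2}$ can be taken arbitrarily small in Theorem \ref{main}. Moreover, every datum in $\cD$ close to $U$ in $\cH^3$ leads to this blow-up after a correction in a fixed finite dimensional subspace of $\cD$, see Proposition \ref{stab}.
\end{remark}

\begin{remark}
The singularity is a two-dimensional effect. The fractional KdV equation is globally well-posed in $L^2(\R)$ for $1<\alpha<2$ \cite{HIKK}.
\end{remark}

\subsection{Multiplier estimates}
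In this subsection and the next, $\frac54\le\alpha\le\frac43$ and the constants do not depend on $\alpha$. We will use the spaces
$$\cY=\{G\in H^{\frac{31}8,\frac85}:G\text{ is even in }y\},\qquad
\|V\|_\cV=\|V\|_{\cH^4}+\sup_{r\ge1}r^{\frac32}\|(1-\chi_r)V\|_{\cH^4}.$$
For $G\in\cY$, both $G$ and $\hat G$ are integrable. The $y$-even part of $H^{4,2}$ embeds compactly in $\cY$. Splitting $\R^2$ into dyadic annuli and using \eqref{prod}, we find for $R\ge1$
\begin{equation}\label{wprod}
\begin{gathered}
\|VV'\|_{H^{4,2}}\lesssim\|V\|_\cV\|V'\|_\cV,\qquad\|\chi_RVW\|_{H^{4,2}}\lesssim R^{\frac12}\|V\|_\cV\|W\|_{\cH^4},\\
\|\chi_RW^2\|_{H^{4,2}}\lesssim R^2\|W\|_{\cH^4}^2 .
\end{gathered}
\end{equation}

Let $\Sigma$ be the algebra of symbols $p\in C^2(\R^2\setminus\{0\})$ with $|\nabla^lp|\lesssim\max(1,|k|^{-l})$ for $l\le2$. Set $d=\xi^2m=\xi^2+\eta^2+|\xi|^{2+\alpha}$.

\begin{lemma}\label{mult}
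{\rm(a)} The symbols $\la k\ra^{\frac18}K$, $\la k\ra^{\frac18}\xi K$, $\la k\ra^{\frac13}\xi^2/d$ and $\la k\ra^{\frac13}\xi\eta/d$ belong to $\Sigma$.

{\rm(b)} If $p\in\Sigma$, then $\|p(D)KG\|_\cV+\|\p_xp(D)KG\|_\cV\lesssim\|G\|_{H^{\frac{31}8,\frac85}}$.
\end{lemma}

\begin{proof}
(a) For $|k|\le1$ we have $d\sim|k|^2$ and $|\nabla^ld|\lesssim|k|^{2-l}$. For $|k|\ge1$ put $\varrho=d^{1/2\beta}$. Then $|\xi|\le\varrho$, $|k|\le\varrho^\beta$ and $|\nabla^l(1/d)|\lesssim1/d$ for $l\le 2$. So $\xi K$ and its first two derivatives are $O(\varrho^{1-\alpha})$, and those of $\xi^2/d=K$ and $\xi\eta/d$ are $O(\varrho^{-\alpha/2})$. It remains to note that $\frac{\alpha-1}\beta>\frac18$ and $\frac\alpha{2\beta}>\frac13$.

(b) By (a), it suffices to show that $\|p(D)F\|_\cV\lesssim\|F\|_{H^{4,8/5}}$ for $p\in\Sigma$. Normalize the right-hand side to $1$. The high frequency part of $p$ has two bounded derivatives. It is therefore bounded on $H^{4,w}$ for $0\le w\le2$, and $H^{4,8/5}\subset\cV$.

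For dyadic $N\le1$, let $\kappa_N$ be the kernel of the part of $p$ where $|k|\sim N$, and let $V_N=\kappa_N*F$. We have $\|\la Nz\ra^2\p^\mu\kappa_N\|_{L^2}\lesssim N^{1+|\mu|}$, hence $\|\p^\mu\kappa_N\|_{L^1}\lesssim N^{|\mu|}$. By Young's inequality,
$$\|\la Nz\ra^{\frac85}\p^\mu V_N\|_{L^2}\lesssim N^{1+|\mu|}\|F\|_{L^1}+N^{\frac85+|\mu|}\||z|^{\frac85}F\|_{L^2}\lesssim N^{1+|\mu|}.$$
Thus $\|V_N\|_{\cH^4}\lesssim N^{3/2}$ and $\|(1-\chi_r)V_N\|_{\cH^4}\lesssim N^{3/2}\la Nr\ra^{-8/5}$, where we use \eqref{prod} when $Nr\le1$. The sum of the last bound over $N$ is $O(r^{-3/2})$.
\end{proof}

\subsection{An approximate inverse}
For small $b>0$ we set
$$R=b^{-9/10},\qquad\tilde G=\chi_{2R}G,\qquad G_1=\chi(RD)\tilde G .$$
On sources supported at distance $O(R)\ll1/b$ from the origin, and at frequencies larger than $1/R$, the operator $\cA$ is a small perturbation of $\p_x\cL$.

\begin{lemma}\label{param}
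To $G\in\cY$ one can associate linearly two functions $V$ and $G_2$, even in $y$, such that
$$\cA V=\p_x(\tilde G-G_1-G_2),\qquad\hat V=0\ \text{ for }|k|\le1/R .$$
If $\|G\|_\cY\le1$, then
\begin{gather*}
\|V\|_\cV+\|V_x\|_\cV+\|\hat V\|_{L^\infty}\lesssim1,\qquad\|V-KG\|_{L^2}\lesssim b^{\frac1{10}},\\
\|\p_xG_1\|_{\cH^4}\lesssim b^{\frac94},\qquad\|G_2\|_{H^5}\lesssim b^3 .
\end{gather*}
As elements of $L^2$, $V$ and $G_2$ depend continuously on $(G,b,\alpha)$.
\end{lemma}

\begin{proof}
Let $\psi=1-\chi(Rk)$ and $\mathcal B=\frac{ib}{\xi m}(E+\nu)$, so that $\cA$ acts as $i\xi m(1-\mathcal B)$. Define
$$\hat V=\sum_{j=0}^{29}\mathcal B^j\big(\psi K\hat{\tilde G}\big),\qquad\hat G_2=m\,\mathcal B^{30}\big(\psi K\hat{\tilde G}\big).$$
The equation for $V$ follows by telescoping. Reality and parity in $y$ are preserved.

We have $EK=-\alpha K(1-K)$ and $E\frac1{\xi m}=-\frac{1+\alpha(1-K)}{\xi m}$, and $\frac1{\xi m}=\frac\xi d$. Also $E^l$ is a combination of the operators $k^\mu\p_k^\mu$ with $|\mu|\le l$. By induction,
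$$\mathcal B^j\big(\psi K\hat{\tilde G}\big)=(bR)^jK\sum_{|\mu|\le j}c_{j\mu}\Big(\frac{\xi k}d\Big)^\mu\Big(\frac\xi{Rd}\Big)^{j-|\mu|}\,\mathcal F\big((z/R)^\mu\tilde G\big),$$
where $c_{j\mu}$ is a linear combination of products $K^nE^{n'}\psi$. These coefficients are supported in $|k|\ge1/R$ and bounded in $\Sigma$. On that set, $\la k\ra^{1/3}\xi/(Rd)$ satisfies the bounds defining $\Sigma$, uniformly in $R$. So the symbol in each term of the sum is $\la k\ra^{-j/3}$ times a bounded element of $\Sigma$.

The functions $(z/R)^\mu\tilde G$ are bounded in $H^{\frac{31}8,\frac85}$, and $bR=b^{1/10}$. With Lemma \ref{mult}, this gives the bounds on $V$, $V_x$, $\hat V$ and $G_2$. The bound on $V-KG$ follows since $\|G_1\|_{L^2}+\|G-\tilde G\|_{L^2}\lesssim R^{-1}$. Finally $\hat G_1$ is bounded and supported in $|k|\le2/R$, so $\|\p_xG_1\|_{\cH^4}\lesssim R^{-5/2}=b^{9/4}$. Continuity is clear from the formulas.
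\end{proof}

\subsection{Local smoothing}
The following weak form of the local smoothing effect is proved in the Appendix.

\begin{lemma}\label{smooth}
Let $I$ be a bounded interval and $A,r,\e>0$. There is a bounded symbol $p$ with compact support such that the following holds. If
$$v_t=i\omega(D)v-av_x+g\quad\text{on }I,\qquad\|a\|_{L^\infty_I\cH^3}\le A,\qquad\|v\|_{L^\infty_IL^2}+\|g\|_{L^\infty_IL^2}\le1,$$
then $\int_I\|v-p(D)v\|_{L^2(B_r)}^2\,dt\le\e$.
\end{lemma}

\section{Solitary waves with nonnegative Fourier transform}

In this section $\alpha=\frac43$. Let
$$\cN(G)=\tfrac12(KG)^2 .$$
By Lemma \ref{mult} and \eqref{wprod}, $\cN$ is a bounded quadratic map from $\cY$ to $H^{4,2}$. It is therefore smooth and compact on $\cY$. If $G=\cN(G)$, then $Q=KG$ solves $\cL Q=\frac12Q^2$, that is, $Q$ is a solitary wave of speed $1$.

The cone $\cP=\{G\in\cY:\hat G\ge0\}$ is invariant under $\cN$, and its elements are even in $x$. Let $\cS$ be the set of nonzero fixed points of $\cN$ in $\cP$. We fix $\phi=\chi*\chi$, so that $\hat\phi\ge0$, and $\zeta=-\phi_x$. To remove the translation invariance in $x$, we consider on $\cY\times\R$ the map
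$$\cT_0(G,\theta)=\big(\cN(G)+\theta\zeta,\ \theta-\la KG,\zeta\ra\big).$$

\begin{theorem}\label{degree}
The set $\cS$ is nonempty and compact. There is a bounded open neighborhood $\cO$ of $\cS\times\{0\}$ such that $\cT_0$ has no other fixed point in $\overline\cO$, and $\deg(I-\cT_0,\cO,0)$ is odd.
\end{theorem}

We will use the standard properties of the Leray-Schauder degree and of the fixed point index in a cone, as in \cite{Am,De}. To compute the index we consider the equation
\begin{equation}\label{hom}
G=\cN(G)+t\phi,\qquad G\in\cP\setminus\{0\},\quad t\ge0 .
\end{equation}
With $Q=KG$ and $f=\hat Q$, it reads $mf=\hat G=\frac12f*f+t\hat\phi$. The function $f$ is even and nonnegative. The open set $\{\hat G>0\}$ contains $0$ and is stable under addition. Hence $\hat G>0$ everywhere, and $f>0$ for $\xi\neq0$.

\subsection{Two inequalities}
For real $a\in L^2(m\,dk)$ we put
$$q(a)=\iint f(k-k')a(k)a(k')\,dk\,dk' .$$

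\begin{lemma}\label{forms}
Assume \eqref{hom}. Then
\begin{equation}\label{q1}
|q(a)|\le2\int ma^2,
\end{equation}
\begin{equation}\label{q2}
q(a)\le\int ma^2\quad\text{if $a$ is odd.}
\end{equation}
If equality holds in \eqref{q2} and $a/f$ is continuous, then $a/f$ is linear.
\end{lemma}

\begin{proof}
We have $2|a(k)a(k')|\le a(k)^2\frac{f(k')}{f(k)}+a(k')^2\frac{f(k)}{f(k')}$. Hence $|q(a)|\le\int a^2\,(f*f)/f$, which gives \eqref{q1}.

Let now $a=gf$ with $g$ odd. Write $f_j=f(k_j)$ and $g_j=g(k_j)$ on the set $\{k_1+k_2+k_3=0\}$. Then
$$\int ma^2=\frac12\int f_1f_2f_3\,g_1^2+t\int\hat\phi fg^2,\qquad q(a)=-\int f_1f_2f_3\,g_2g_3 .$$
All these integrals converge absolutely, by the first identity and the Cauchy-Schwarz inequality. Symmetrizing, we obtain
$$\int ma^2-q(a)=\frac16\int f_1f_2f_3\,(g_1+g_2+g_3)^2+t\int\hat\phi fg^2\ge0 .$$
In case of equality $g$ is additive.
\end{proof}

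In the variable $z$, \eqref{q2} says that $\la Qv,v\ra\le\la\cL v,v\ra$ whenever $v(-z)=-v(z)$. The even and odd parts of $a$ are orthogonal for both quadratic forms. Thus, if $a_o$ is the odd part of $a$, Lemma \ref{forms} yields
\begin{equation}\label{q3}
\int ma_o^2\le2\int ma^2-q(a).
\end{equation}

\subsection{\textit{A priori} estimates}

\begin{proposition}\label{apriori}
The solutions $(G,t)$ of \eqref{hom} form a bounded subset of $\cY\times\R$.
\end{proposition}

\begin{proof}
Set $M=\int f^2$ and $\cE=\int mf^2$.

\smallskip
\noindent\emph{Step 1: low frequencies.} Apply \eqref{q1} to the indicator function of $[1,2N+1]\times[-N,N]$. This gives
\begin{equation}\label{morrey}
\int_{|k|\le N}f\le C_N,\qquad N\ge1 .
\end{equation}
Since $f\ge tK\hat\phi$, it follows that $t\le C$.

\smallskip
\noindent\emph{Step 2: Pohozaev identities.} We have $Ef\in L^2(m\,dk)$, because $|EK|\le\alpha K$ and $E\hat G\in L^2$. Pair the equation for $f$ with $f$ and with $Ef$. Since $1+\beta=\frac83$, we get
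$$\cE=\tfrac12q(f)+O(\sqrt M),\qquad-2\cE+\tfrac23M=-\tfrac89q(f)+O(\sqrt M).$$
Hence $\cE=3M+O(\sqrt M)$.

\smallskip
\noindent\emph{Step 3: $M$ is bounded.} Let $\e$ be a small absolute constant. If $M$ is large, then $\cE\le4M$ and $q(f)\ge(2-\e)\cE$. For $0<\ell\le\e$ let
$$D_\ell=[\ell,2\ell]\times[-\e\ell,\e\ell],\qquad S_\ell=\{\ell/4\le|\xi|\le\ell/\e\}.$$
We claim that
\begin{equation}\label{shift}
m(k+h)\le(1+C\e)\,m(k)\qquad\text{for }h\in D_\ell,\ k\notin S_\ell .
\end{equation}
If $|\xi|>\ell/\e$, then $|\xi+h_1|=(1+O(\e))|\xi|$ and $|h_2|\le\e^2|\xi|$, and the claim follows. If $|\xi|<\ell/4$, then $\max(3|\xi|,\frac34\ell)\le|\xi+h_1|\le3\ell$, so that $m(k+h)\le1+C\e+\frac29\eta^2/\xi^2$.

Fix $\lceil\e^{-2}\rceil$ values of $\ell$ for which the strips $S_\ell$ are disjoint. For one of them, $\int_{S_\ell}mf^2\le\e^2\cE$. Let $f_0$ be equal to $f$ outside $S_\ell$ and to $0$ on $S_\ell$. By \eqref{q1}, $q(f_0)\ge(2-C\e)\cE$. For $h\in D_\ell$, take $a=f_0(\cdot-h)$. Then $q(a)=q(f_0)$, and $\int ma^2\le(1+C\e)\cE$ by \eqref{shift}. So \eqref{q3} gives
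$$\|f_0(\cdot-h)-f_0(\cdot+h)\|_{L^2}^2\le C\e\cE .$$
It follows that
$$2M-2(f*f)(2h)=\|f(\cdot-h)-f(\cdot+h)\|_{L^2}^2\le C\e M .$$
We now fix $\e$ so small that $(f*f)(2h)\ge M/2$. Then $mf\ge M/4$ on $2D_\ell$, where $m$ is bounded. As $\ell$ belongs to a fixed finite set, \eqref{morrey} bounds $M$. By Step 2, $\cE$ is bounded too.

\smallskip
\noindent\emph{Step 4: regularity.} The symbol $K$ lies in $L^p$ for every $p>2$. Therefore $f=K^{1/2}\cdot m^{1/2}f$ is bounded in $L^{7/5}$. Using $f=K(\frac12f*f+t\hat\phi)$ with the inequalities of Young and H\"older, we bound $f$ in $L^{7/6}$ and then in $L^1$. So $Q$ is bounded in $L^2\cap L^\infty$. Since $K\lesssim\la k\ra^{-1/8}$ and $\|Q^2\|_{H^s}\lesssim\|Q\|_{L^\infty}\|Q\|_{H^s}$, it is bounded in every $H^s$.

\smallskip
\noindent\emph{Step 5: $Q$ tends to $0$ at infinity, uniformly.} Otherwise there are solutions $Q_n$ and points $|z_n|\to\infty$ such that $Q_n(\cdot+z_n)$ converges, weakly in $H^s$ and locally uniformly, to some $Q_\infty\ne0$. The limit solves $Q_\infty=\frac12K(Q_\infty^2)$. Hence $\la Q_\infty^2,Q_\infty\ra=2\cE_\infty$, where $\cE_\infty=\la\cL Q_\infty,Q_\infty\ra\in(0,\infty)$. Consider the odd functions
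$$v_n(z)=Q_\infty(z-z_n)-Q_\infty(-z-z_n).$$
Since $Q_n$ is even, $\la Q_nv_n,v_n\ra\to4\cE_\infty$, while $\la\cL v_n,v_n\ra\to2\cE_\infty$. This contradicts \eqref{q2}.

\smallskip
\noindent\emph{Step 6: weights.} We have $|K|+|k||\nabla K|\lesssim1$, so $|K(k)-K(k')|\lesssim\min(1,|k-k'|/|k|)$. By the Gagliardo formula for the $H^{9/10}$ norm and Hardy's inequality, multiplication by $K$ is bounded on $H^{9/10}(\R^2_k)$. In other words $K(D)$ is bounded on $H^{0,9/10}$. From $G=\frac12Q\,KG+t\phi$ we deduce
$$\|G\|_{H^{0,9/10}}\le C\sup_{|z|\ge r}|Q|\ \|G\|_{H^{0,9/10}}+C_r .$$
By Step 5 we can absorb the first term. So $G$, and then $Q$, are bounded in $H^{0,9/10}$. By interpolation with Step 4, $Q$ is bounded in $H^{4,4/5}$. Thus $G$ is bounded in $H^{4,8/5}$.
\end{proof}

\subsection{Proof of Theorem \ref{degree}}
The index of $\cN$ relative to $\cP$ equals $1$ on small balls, because $\cN$ is quadratic. It equals $0$ on large balls, by Proposition \ref{apriori} and the homotopy $\cN+t\phi$. Hence $\cS$ is compact and has index $-1$. In particular it is not empty.

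Write $\cY=\cY_e\oplus\cY_o$ according to parity in $x$. Let $\cO_e$ be a small neighborhood of $\cS$ in $\cY_e$, and let $\pi:\cY_e\to\cP$ be the metric projection. Suppose that $G\in\overline{\cO_e}$ solves
$$G=(1-s)\cN(\pi G)+s\cN(G),\qquad0\le s\le1 .$$
The positive and negative parts of the real function $\hat G$ then satisfy $\hat G_-\le(K\hat G_+)*(K\hat G_-)$. Given $L$, we can take $\cO_e$ so small that $\hat G>0$ for $|k|\le L$. Then
$$\|\hat G_-\|_{L^1}\le CL^{-1/8}\|\hat G_-\|_{L^1}.$$
For $L$ large this forces $G\in\cP$, hence $G\in\cS$. So $\cN$ has no fixed point in $\overline{\cO_e}\setminus\cS$. By homotopy and by the definition of the index,
$$\deg(I-\cN,\cO_e,0)=\deg(I-\cN\circ\pi,\cO_e,0)=-1 .$$

Next, for $G=G_e+G_o$, the components of $(I-\cT_0)(G,\theta)$ in $\cY_e$ and in $\cY_o\times\R$ are
$$G_e-\cN(G_e)-\cN(G_o)\qquad\text{and}\qquad\big(G_o-KG_e\,KG_o-\theta\zeta,\ \la KG_o,\zeta\ra\big).$$
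The second one is linear in $(G_o,\theta)$, of the form identity minus compact. We claim that it is injective when $G_e\in\cS$.

Let $(G_o,\theta)$ be in the kernel, and put $Q=KG_e$ and $v=KG_o$. Then $(\cL-Q)v=\theta\zeta$. We have $(\cL-Q)Q_x=0$ and
\begin{equation}\label{zeta}
\la\zeta_x,Q\ra=-\la\zeta,Q_x\ra=\int\xi^2\hat\phi f>0 .
\end{equation}
Pairing with $Q_x$ gives $\theta=0$. Thus $a=-i\hat v$ gives equality in \eqref{q2}. The quotient $a/f=-i\hat G_o/\hat G_e$ is continuous, hence linear. It is even in $\eta$, so $v$ is a multiple of $Q_x$. The condition $\la v,\zeta\ra=0$ and \eqref{zeta} give $v=0$, which proves the claim.

Shrinking $\cO_e$, we may assume that this linear map is invertible for all $G_e\in\overline{\cO_e}$. Let $\cO$ be the product of $\cO_e$ with the unit ball of $\cY_o\times\R$. The fixed points of $\cT_0$ in $\overline\cO$ are then the points of $\cS\times\{0\}$. By the Sard-Smale theorem, $I-\cN$ on $\cO_e$ has an arbitrarily small regular value $c\in\cY_e$, and $c$ has an odd number of preimages. The point $(c,0)$ has the same preimages under $I-\cT_0$ in $\cO$. At each of them the derivative is block diagonal and invertible. So $\deg(I-\cT_0,\cO,0)$ is a sum of an odd number of terms $\pm1$. \qed

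\section{Proof of Theorem \ref{profile}}

In this section $\frac54\le\alpha\le\frac43$, $b$ is small, $R=b^{-9/10}$ and $(G,\theta)\in\overline\cO$. We first solve
\begin{equation}\label{Utheta}
\cA U=UU_x+\theta\zeta_x
\end{equation}
for the pair $(U,\theta)$, and then choose $b$ so that $\theta=0$. We look for $U=V+W$, where $V$ is given by Lemma \ref{param}.

\subsection{The far field}

\begin{lemma}\label{far}
There is $C_1$ such that, for $b$ small, the equation
\begin{equation}\label{Weq}
\cA W=\p_x(F+G_1+G_2),\qquad F=\tfrac12(1-\chi_R)(V+W)^2,
\end{equation}
has a unique solution with $\|W\|_{\cH^4}\le C_1b^{5/4}$. It is even in $y$, and $\|F\|_{H^4}\lesssim b^{5/2}$.
\end{lemma}

\begin{proof}
Given $W'$ in this ball, put $U'=V+W'$ and $a=(1-\chi_R)U'$. Let $W$ solve
$$\cA W-aW_x=aV_x-\tfrac12(\p_x\chi_R)U'^2+\p_x(G_1+G_2).$$
The solutions of \eqref{Weq} in the ball are the fixed points of $W'\mapsto W$.

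In the first two terms on the right, we may multiply each of $V_x$ and $U'$ by $1-\chi_{R/2}$. Since $R^{-3/2}=b^{27/20}$, Lemma \ref{param} gives
$$\|a\|_{\cH^4}+\|(1-\chi_{R/2})U'\|_{\cH^4}+\|(1-\chi_{R/2})V_x\|_{\cH^4}\lesssim b^{\frac54}.$$
So Lemma \ref{stat} applies. By \eqref{prod}, the right-hand side has $\cH^4$ norm at most $C_0b^{9/4}+O(b^{5/2})$, with $C_0$ independent of $C_1$. If $C_1=16C_0$, the ball is mapped to itself.

For two inputs $W_1',W_2'$, the difference of the outputs solves
$$(\cA-a_1\p_x)(W_1-W_2)=(a_1-a_2)\p_xW_2+\cdots,$$
where the dots stand for the difference of the right-hand sides. The whole source is $O(b^{5/4}\|W_1'-W_2'\|_{\cH^3})$ in $\cH^3$. Thus the map is a contraction for the $\cH^3$ norm, with constant $O(b^{1/4})$, and the ball is closed for that norm. Parity follows from uniqueness, and the bound on $F$ from \eqref{prod}.
\end{proof}

\subsection{The fixed point problem}
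With $U=V+W$, we define on $\overline\cO$
$$\cT_{b,\alpha}(G,\theta)=\big(\tfrac12\chi_RU^2+\theta\zeta,\ \theta-\la U,\zeta\ra\big).$$
At a fixed point, $G$ is supported in $|z|\le 2R$, so that $\tilde G=G$. Then $\cA U=\p_x(G+F)$, which is \eqref{Utheta}.

Since $R^{1/2}b^{5/4}$ and $R^2b^{5/2}$ are small, \eqref{wprod} shows that $\cT_{b,\alpha}(\overline\cO)$ is bounded in $H^{4,2}\times\R$, uniformly in $b$ and $\alpha$. So all these maps take values in one compact subset of $\cY\times\R$.

They are also jointly continuous in $(G,\theta,b,\alpha)$ for $b>0$. Indeed, along a convergent sequence of parameters, every weak limit of $W$ in $\cH^4$ solves the limiting equation \eqref{Weq} in the ball of Lemma \ref{far}. By uniqueness $U$ converges locally uniformly, and compactness gives the convergence in $\cY$.

Let now $(b,\alpha)\to(0,\frac43)$. The symbol $K$ converges uniformly to its value at $\alpha=\frac43$. By Lemmas \ref{param} and \ref{far}, $\cT_{b,\alpha}-\cT_0$ tends to $0$ in $L^2\times\R$, uniformly on $\overline\cO$. By interpolation the same is true in $\cY\times\R$.

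It follows from Theorem \ref{degree} that there are $b_0>0$ and $\alpha_1<\frac43$ such that, for $0<b\le b_0$ and $\alpha_1\le\alpha\le\frac43$, $\cT_{b,\alpha}$ has no fixed point on $\p\cO$ and
\begin{equation}\label{degb}
\deg(I-\cT_{b,\alpha},\cO,0)\ne0 .
\end{equation}
Moreover the fixed points approach $\cS\times\{0\}$ as $(b,\alpha)\to(0,\frac43)$, and the corresponding $U$ approach $K\cS$ in $\cH^3$. In view of \eqref{zeta}, we may assume that all fixed points satisfy
\begin{equation}\label{lower}
\la\zeta_x,U\ra\ge c,\qquad\hat G(0)\ge c,\qquad\int_{|k|\ge1}|\hat U|^2\ge c,
\end{equation}
for a fixed $c>0$.

\subsection{The mass balance}
Let $\varphi$ be a smooth even symbol, equal to $0$ near the origin and to $1$ outside a compact set. We multiply the Fourier transform of \eqref{Utheta} by $\varphi\overline{\hat U}$, take the real part and integrate. There is no boundary term on $\{\xi=0\}$, because $E$ is tangent to that line. Using $\int U^2U_x=0$, we find
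\begin{equation}\label{mass}
\theta\la\zeta_x,\varphi(D)U\ra=b\int\Big(s_c\varphi-\frac12E\varphi\Big)|\hat U|^2+\la UU_x,(1-\varphi)(D)U\ra .
\end{equation}
The two terms under the integral have opposite signs. Each of them dominates in one regime.

\begin{lemma}\label{plus}
Let $\alpha_1\le\alpha<\frac43$. If $b$ is small enough, depending on $\alpha$, then $\theta>0$ at every fixed point of $\cT_{b,\alpha}$.
\end{lemma}

\begin{proof}
Take $\varphi=1-\chi(k/N)$ with $N=b^{1/2}$. Since $\hat V$ is bounded and $\|W\|_{\dot H^{1/2}}\lesssim b^{5/4}$,
$$\|\hat U\|_{L^2(N\le|k|\le2N)}\lesssim N,\qquad\||k|^{\frac12}\hat U\|_{L^2(|k|\le2N)}\lesssim N^{\frac32}.$$
From $\frac12U^2=G-\theta\zeta+F$ we also get $\|\widehat{U^2}\|_{L^2(|k|\le2N)}\lesssim N$. Thus the term containing $E\varphi$ in \eqref{mass} is $O(bN^2)$, and the last term is $O(N^3)$. By \eqref{lower}, the right-hand side of \eqref{mass} is at least $cs_cb-Cb^{3/2}$, which is positive for small $b$. The factor multiplying $\theta$ is at least $c-o(1)$.
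\end{proof}

\begin{lemma}\label{minus}
Let $\alpha=\frac43$. If $b$ is small enough, then $\theta<0$ at every fixed point of $\cT_{b,\alpha}$.
\end{lemma}

\begin{proof}
Now $s_c=0$ and $2\nu=1+\beta$. Let $\Omega_b=[b,2b]\times[-b,b]$. Choose an admissible symbol $\varphi_1$, radial and nondecreasing, with $E\varphi_1>0$ on $\Omega_b$. We use \eqref{mass} with $\varphi=\varphi_1\circ\tau_{1/N}$ and let $N\to0$, keeping $b$ fixed. The last term is $O(N^{1/2}\|U^2\|_{L^2}\|U\|_{\dot H^{1/2}})$. Hence
$$\theta\la\zeta_x,U\ra=-\frac b2\lim_{N\to0}\int E\varphi_1(k)\,|N^\nu\hat U(\tau_Nk)|^2\,dk .$$
It suffices to show that $\|N^\nu\hat U\circ\tau_N\|_{L^2(\Omega_b)}$ has a positive limit.

For $g\in H^2$ define
$$\Theta g(k)=-\frac{i\xi}b\int_0^\infty\rho^\nu\big(e^{i\Phi/b}\hat g\big)(\tau_\rho k)\,d\rho .$$
This integral converges absolutely in $L^2(\Omega_b)$. Indeed $\xi\ge\rho b$ on $\tau_\rho\Omega_b$, so that
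$$\|\Theta g\|_{L^2(\Omega_b)}\le2\int_0^\infty\|\hat g\|_{L^2(\tau_\rho\Omega_b)}\,d\rho\lesssim\int_0^\infty\frac{\|g\|_{H^2}}{\la\rho b\ra^2}\,d\rho\lesssim\frac1b\|g\|_{H^2}.$$
For small $N$ we have $\hat U=\hat W$ on $\tau_N\Omega_b$. By \eqref{res} and \eqref{Weq}, the limit in question is $\|\Theta(F+G_1+G_2)\|_{L^2(\Omega_b)}$. By Lemmas \ref{param} and \ref{far},
\begin{equation}\label{err}
\|\Theta(F+G_2)\|_{L^2(\Omega_b)}\lesssim b^{\frac32}.
\end{equation}

It remains to bound $\Theta G_1$ from below. Write $k=b\kappa$ with $\kappa\in[1,2]\times[-1,1]$, and let $g_b(k)=\chi(k)\hat G(k/R)$. Then
$$\Theta G_1(b\kappa)=-i\kappa_1\int_0^\infty e^{i\Psi_b(\rho)}\rho^\nu g_b(bR\,\tau_\rho\kappa)\,d\rho,$$
$$\Psi_b(\rho)=\kappa_1\rho+\Big(b^\alpha\kappa_1^{1+\alpha}+\frac{\kappa_2^2}{\kappa_1}\Big)\frac{\rho^{1+\alpha}}{1+\alpha}.$$
The function $G$ is bounded in $L^1$ and supported in $|z|\le2R$. So $g_b$ is supported in $|k|\le2$, and each of its derivatives is bounded uniformly in $b$. Consequently, uniformly in $b$ and $\kappa$,
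$$\big|\p_\rho^l\big(\rho^\nu g_b(bR\,\tau_\rho\kappa)\big)\big|\lesssim\rho^{\nu-l},\qquad|\p_\rho^l(1/\Psi_b')|\lesssim\rho^{-l}.$$
We split the integral smoothly at $\rho\sim1$, and integrate by parts three times in the unbounded part. The integrand becomes $O(\rho^{-5/3})$. Since $bR\to0$, we may then pass to the limit. Uniformly in $\kappa$ and in the fixed point,
$$\Theta G_1(b\kappa)=-i\kappa_1\hat G(0)\,\mathcal I(\kappa)+o(1)\quad\text{as }b\to0,\qquad\mathcal I(\kappa)=\int_0^\infty e^{i\Psi_0(\rho)}\rho^\nu\,d\rho .$$
The oscillatory integral $\mathcal I$ is continuous in $\kappa$, and $|\mathcal I(\kappa_1,0)|=\Gamma(\nu+1)\kappa_1^{-\nu-1}\ne0$. With \eqref{lower}, this gives $\|\Theta G_1\|_{L^2(\Omega_b)}\gtrsim b$, which dominates \eqref{err}.
\end{proof}

\subsection{Conclusion}
Fix $b_*\le b_0$ so small that Lemma \ref{minus} applies. By compactness and continuity, there is $\alpha_0\in[\alpha_1,\frac43)$ such that $\theta<0$ at all fixed points of $\cT_{b_*,\alpha}$ whenever $\alpha_0<\alpha\le\frac43$.

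Let $\alpha_0<\alpha<\frac43$, and choose $b_1<b_*$ as in Lemma \ref{plus}. By \eqref{degb} and the Leray-Schauder continuation theorem, the set
$$\{(b,G,\theta)\in[b_1,b_*]\times\cO:\cT_{b,\alpha}(G,\theta)=(G,\theta)\}$$
has a connected subset which meets both $\{b=b_1\}$ and $\{b=b_*\}$. On this subset $\theta$ changes sign, so it vanishes somewhere. The corresponding $U$ solves \eqref{Ueq}, and $U\ne0$ by \eqref{lower}. Since $b_*$ can be taken arbitrarily small, the last assertion of Theorem \ref{profile} follows as well. \qed

\section{Proof of Theorem \ref{main}}

In this section $b$ and $U$ are fixed, and the constants may depend on them. We do not need $\alpha$ to be close to $\frac43$.

\begin{proposition}\label{stab}
Let $1\le\alpha\le\frac43$ and $b>0$, and let $U\in\cH^4$ solve \eqref{Ueq}. There are $\delta,\e_0,C>0$ and a finite dimensional space $\cZ\subset\cD$ with the following property. If $w^0\in\cD$ and $\|w^0-U\|_{\cH^3}\le\e\le\e_0$, then for some $e\in\cZ$ the solution of \eqref{weq} with $w(0)=w^0+e$ exists for all $\sigma\ge0$ and satisfies
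$$\|w(\sigma)-U\|_{\cH^3}\le C\e e^{-\delta\sigma}.$$
\end{proposition}

Theorem \ref{main} follows from Theorem \ref{profile} and this proposition. Indeed $\cD$ is dense in $\cH^3$, and \eqref{ssv} gives \eqref{conv} with $\gamma=\delta/b$. The two rates follow by scaling, since the $\cH^3$ norm controls $\|\cdot\|_{L^\infty}$ and $\|D_x^{\alpha/2}\cdot\|_{L^2}$.

\subsection{Energy estimates}
The difference $v=w-U$ solves, with $\iota=1$,
\begin{equation}\label{veq}
v_\sigma=\cA v-\p_x(Uv)-\iota vv_x .
\end{equation}
The value $\iota=0$ gives the linearized equation. It is solved for data in $\cH^3$ by the regularization used in Lemma \ref{stat}. By \eqref{decay}, \eqref{prod} and \eqref{transp}, it defines a strongly continuous semigroup $S(\sigma)=e^{\sigma\mathcal M}$ on $\cH^2$.

\begin{lemma}\label{LY}
Let $(j,\iota)$ be $(2,0)$ or $(3,1)$, and let $v\in L^\infty(0,1;\cH^{j+1})$ solve \eqref{veq}. If $\iota=1$, assume that $\sup\|v\|_{\cH^3}$ is small. Then $\|v(\sigma)\|_{\cH^j}\lesssim\|v(0)\|_{\cH^j}$ for $0\le\sigma\le1$ and, for some $C$ and $r$ independent of $v$,
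\begin{equation}\label{ly}
\|v(1)\|_{\cH^j}^2\le e^{-b/8}\|v(0)\|_{\cH^j}^2+C\int_0^1\|v\|_{L^2(B_r)}^2\,d\sigma .
\end{equation}
\end{lemma}

\begin{proof}
Write $U$ as the sum of a function in $C_0^\infty(B_{r_0})$ and a function which is small in $\cH^4$. By \eqref{decay}, \eqref{prod} and \eqref{transp},
$$\frac d{d\sigma}\|v\|_{\cH^j}^2\le-\frac b4\|v\|_{\cH^j}^2+C\|v\|_{H^j(B_{r_0})}^2 .$$
This gives the first bound. To obtain \eqref{ly}, it suffices to prove that for every $\e>0$ there are $C_\e$ and $r$ with
\begin{equation}\label{loc}
\int_0^1\|v\|_{H^j(B_{r_0})}^2\,d\sigma\le\e\sup_{[0,1]}\|v\|_{\cH^j}^2+C_\e\int_0^1\|v\|_{L^2(B_r)}^2\,d\sigma .
\end{equation}

Let $\tilde v$ and $\tilde U$ be obtained from $v$ and $U$ through \eqref{ssv}. For $0\le\sigma\le1$ these affine changes of variables are bounded together with their inverses, so we may prove \eqref{loc} for $\tilde v$, with a larger ball $B$ on the left. For $|\mu|=j$, the function $\p^\mu\tilde v$ solves the equation of Lemma \ref{smooth} with
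$$a=\tilde U+\iota\tilde v,\qquad g=-[\p^\mu,a]\tilde v_x-\p^\mu(\tilde U_x\tilde v),\qquad\|g\|_{L^2}\lesssim\|\tilde v\|_{\cH^j}.$$
So, up to an admissible error, $\p^\mu\tilde v$ can be replaced by $p(D)\p^\mu\tilde v$.

The operators $p(D)\p^\mu:\cH^j\to L^2(B)$ and the restriction $\cH^j\to H^{j-1}(B)$ are compact. Now any compact operator $\mathcal K$ on $\cH^j$ satisfies $\|\mathcal Kf\|\le\e\|f\|_{\cH^j}+r\|f\|_{L^2(B_r)}$ for $r$ large. Otherwise there would be a weakly null sequence of unit vectors with $\|\mathcal Kf_n\|\ge\e$. This proves \eqref{loc}.
\end{proof}

\subsection{The linearized flow}
By density, \eqref{ly} holds for $v=S(\sigma)v_0$ with any $v_0\in\cH^2$. Along a weakly null sequence of data, the integral in \eqref{ly} tends to $0$. Hence the essential norm of $S(1)$ is at most $e^{-b/16}$.

We now use the spectral theory of quasi-compact semigroups \cite[Corollary IV.2.11 and Theorem V.3.1]{EN}. For $0<\delta<b/16$, the spectrum of $\mathcal M$ in $\{\operatorname{Re}\ge-\delta\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. We fix $\delta$ so that none of them has real part $-\delta$. Let $\Pi$ be the associated spectral projection, which is real, and let $\cZ_u$ be its range. There are $\delta_-<\delta<\delta_+$ and a Euclidean norm $|\cdot|$ on $\cZ_u$ such that
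\begin{equation}\label{split}
\|S(\sigma)(1-\Pi)\|_{\cH^2\to\cH^2}\lesssim e^{-\delta_+\sigma},\qquad(\mathcal Mc,c)\ge-\delta_-|c|^2\quad(c\in\cZ_u).
\end{equation}
Since $\cD$ is dense, there is a subspace $\cZ\subset\cD$ such that $\Pi:\cZ\to\cZ_u$ is an isomorphism.

\subsection{Proof of Proposition \ref{stab}}
For $c\in\cZ_u$ with $|c|\le\e$, let $e\in\cZ$ be determined by $\Pi(w^0+e-U)=c$. Let $w$ be the solution with datum $w^0+e$ given by Theorem \ref{lwp}, and let $v=w-U$. Then $\|v(0)\|_{\cH^3}\lesssim\e$. Let $\sigma_c$ be the supremum of the times up to which $w$ exists and
\begin{equation}\label{trap}
|\Pi v(\sigma)|\le\e e^{-\delta\sigma}.
\end{equation}
We claim that, if $\e_0$ is small,
\begin{equation}\label{boot}
\|v(\sigma)\|_{\cH^3}\le C\e e^{-\delta\sigma}\qquad\text{for }\sigma<\sigma_c .
\end{equation}

By continuity, we may assume the weaker bound $\|v(\sigma)\|_{\cH^3}\le\e^{2/3}e^{-\delta\sigma}$. Then $\|vv_x\|_{\cH^2}\lesssim\e^{4/3}e^{-2\delta\sigma}$. Duhamel's formula, \eqref{split} and \eqref{trap} give $\|v(\sigma)\|_{\cH^2}\lesssim\e e^{-\delta\sigma}$. Lemma \ref{LY} with $j=3$ then yields
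$$\|v(n+1)\|_{\cH^3}\le e^{-b/16}\|v(n)\|_{\cH^3}+C\e e^{-\delta n},\qquad n\in\mathbb N .$$
Since $\delta<b/16$, this gives \eqref{boot} at integer times. The first bound of Lemma \ref{LY} gives it at all times.

If $\sigma_c<\infty$, then by \eqref{boot} the solution continues beyond $\sigma_c$, and equality holds in \eqref{trap} at $\sigma_c$. We have $(\Pi v)_\sigma=\mathcal M\Pi v-\Pi(vv_x)$. So, at any time $\sigma\le\sigma_c$ where equality holds in \eqref{trap},
$$\frac d{d\sigma}\big(e^{2\delta\sigma}|\Pi v|^2\big)\ge2(\delta-\delta_-)\e^2-C\e^3>0 .$$

Suppose that $\sigma_c<\infty$ for every $c$. This transversality and the continuous dependence in Theorem \ref{lwp} show that $\sigma_c$ is continuous in $c$, and that $\sigma_c=0$ when $|c|=\e$. Then $c\mapsto e^{\delta\sigma_c}\Pi v(\sigma_c)$ is a continuous retraction of the ball $\{|c|\le\e\}$ onto its boundary, which is impossible. Hence $\sigma_c=\infty$ for some $c$, and \eqref{boot} concludes the proof. \qed

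\section{Final remarks}

Theorem \ref{main} settles the conjecture of \cite{LPS} only for $\alpha$ close to $\frac43$, and the proof gives no numerical value for $\alpha_0$. The critical case $\alpha=\frac43$ is not covered, and neither is the fKP-II equation.

Proposition \ref{stab} holds for all $1\le\alpha\le\frac43$. Thus, in order to prove blow-up for the KP-I version of the Benjamin-Ono equation, it would be enough to find a nonzero solution $U\in\cH^4$ of \eqref{Ueq} with $\alpha=1$ and some $b>0$. One could try to continue the profiles of Theorem \ref{profile} in $\alpha$. This requires \textit{a priori} bounds when $b$ is not small, which we do not have.

We do not know the dimension of $\cZ_u$. By analogy with \cite{MRS,La}, one may expect that for profiles bifurcating from ground states all the unstable directions come from symmetries, so that the blow-up is stable.

\appendix
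\section{Proof of Lemma \ref{smooth}}

The constants below depend only on $I$, $A$ and $r$. Let $h:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $L,N\ge4$ we set
$$p_\pm=h\Big(\pm\frac\eta{L\xi}\Big)h\Big(\frac{|\eta|}2\Big),\qquad p_0=\Big(1-h\Big(\frac\eta{L\xi}\Big)-h\Big(-\frac\eta{L\xi}\Big)\Big)h\Big(\frac{|\xi|}N\Big).$$
The symbol $p=1-p_+-p_--p_0$ has compact support.

Let $\pi$ be one of $p_+,p_-,p_0$, multiplied by $h(|\xi|/\e')\chi(\e'k)$ with $0<\e'<1$. This factor makes the computations below legitimate, and it is removed at the end by letting $\e'\to0$. The symbol $\pi$ is real and even, and $|\pi|+|\xi||\nabla\pi|\lesssim1$ uniformly in $L,N,\e'$. Distinguishing whether $|k-k'|\ge|\xi'|/2$ or not, we get
$$|\pi(k)-\pi(k')|\,|\xi'|\lesssim|k-k'| .$$
Since $\||k|\hat a\|_{L^1}\lesssim\|a\|_{\cH^3}$, the commutator $[\pi(D),a]\p_x$ is bounded on $L^2$. Thus $w=\pi(D)v$ satisfies
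$$w_t=i\omega(D)w-aw_x+g',\qquad\|w\|_{L^\infty_IL^2}+\|g'\|_{L^\infty_IL^2}\lesssim1 .$$

Choose a real Schwartz function $\vartheta$ on $\R$, with spectrum in $[-1,1]$ and $\vartheta\ge1$ on $[-r,r]$. Let $\psi$ be a primitive of $\vartheta^2$. In the derivative of $\int\psi w^2$, with $\psi=\psi(y)$ or $\psi=\psi(x)$, the terms $aw_x$ and $g'$ contribute $O(1)$.

\smallskip
\noindent\emph{Large slopes.} For $p_\pm$ we use the weight $\psi(y)$. Since $\p_x^{-1}$ is skew-adjoint and commutes with functions of $y$,
$$\frac d{dt}\int\psi(y)w^2=-2\int(\vartheta(y)w)\,\p_x^{-1}\p_y(\vartheta(y)w)+O(1).$$
On the spectrum of $\vartheta(y)w$ we have $\pm\eta/\xi\ge L/2$. Integrating in time, we obtain
$$\int_I\|w\|_{L^2(B_r)}^2\,dt\lesssim L^{-1}.$$

\smallskip
\noindent\emph{Bounded slopes.} For $p_0$ we use the weight $\psi(x)$. For fixed $\eta$, the commutator $[\psi,i\omega(D)]$ has the kernel
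$$-\widehat{\vartheta^2}(\xi-\xi')\,\frac{\omega(\xi,\eta)-\omega(\xi',\eta)}{\xi-\xi'}.$$
When $(\xi,\eta)$ and $(\xi',\eta)$ are in the support of $p_0$ and $|\xi-\xi'|\le2$, the quotient equals $(1+\alpha)|\xi\xi'|^{\alpha/2}+O(L^2)$. Hence
$$\frac d{dt}\int\psi(x)w^2=-(1+\alpha)\|\vartheta(x)D_x^{\frac\alpha2}w\|_{L^2}^2+O(L^2).$$
The commutator $[D_x^{\alpha/2},\vartheta(x)]$ is bounded on $L^2$, and $|\xi|\ge N-1$ on the spectrum of $\vartheta(x)w$. Therefore
$$\int_I\|w\|_{L^2(B_r)}^2\,dt\lesssim L^2N^{-\alpha}.$$
We conclude by choosing first $L$ and then $N$ large. \qed

\end{document}
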